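\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[centering,vscale=0.75,hscale=0.75]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{recollection}[thm]{Recollection}
\newtheorem{construction}[thm]{Construction}
\newtheorem{notation}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Fpbar}{\overline{\mathbb F}_p}
\newcommand{\bA}{\mathbb A}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Ga}{\mathbb G_{\mathrm a}}
\newcommand{\gH}{\mathbf H}
\newcommand{\gU}{\mathbf U}
\newcommand{\gQ}{\mathbf Q}
\newcommand{\cO}{\mathcal O}
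\newcommand{\cT}{\mathcal T}
\newcommand{\cA}{\mathcal A}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\title[Bounding finite quotients with Lang torsors]{Bounding finite quotients of hyperbolic triangle groups with Lang torsors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To every finite quotient of a Kac--Moody--Steinberg triangle group over $\Fp$ with $p\geq 11$, we attach an \'etale covering of the affine space $\bA^3_{\Fp}$. From its behaviour at infinity we deduce that for $p\geq 31$, five of the six hyperbolic Kac--Moody--Steinberg groups of Caprace, Conder, Kaluba and Witzel are not residually finite.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper shows, by means of wildly ramified coverings in characteristic $p$, that some explicit hyperbolic groups are not residually finite.
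\medskip

Let $p$ be an odd prime. A \textit{type} is a family $A=(a_{ij})$, indexed by the pairs of distinct elements of $\{1,2,3\}$, such that $a_{ij}\in\{1,2\}$ and $a_{ij}a_{ji}\leq 2$. Let $\Gamma_A(p)$ be the group with generators $x_1,x_2,x_3$ and relations $x_i^p=1$ and
\begin{equation}\label{relations}
\begin{aligned}
&[x_j,x_i,x_j]=[x_j,x_i,x_i]=1 && \text{if } a_{ij}=a_{ji}=1,\\
&[x_j,x_i,x_j]=[x_j,x_i,x_i,x_j]=[x_j,x_i,x_i,x_i]=1 && \text{if } a_{ij}=2,
\end{aligned}
\end{equation}
where commutators are left-normed. We picture $A$ as a triangle with an arrow $i\to j$ whenever $a_{ij}=2$. Up to renumbering there are seven types. We say that $A$ is \textit{exceptional} if it has three arrows and they do not form an oriented cycle. There is one exceptional type.
\medskip

The $\Gamma_A(p)$ are Kac--Moody--Steinberg groups, in the terminology of Ershov and Jaikin-Zapirain \cite{EJ}. Caprace, Conder, Kaluba and Witzel \cite{CCKW} studied them in connection with Gromov's question \cite{Gromov} whether every hyperbolic group is residually finite. The six types with at least one arrow give hyperbolic groups. For large $p$ these groups have property (T), so Agol's theorem on cubulated groups \cite{Agol} says nothing about them. They are nevertheless rich in finite quotients. Some of them have finite simple quotients of arbitrarily large rank \cite{CCKW}, and some have infinitely many alternating quotients \cite{CK}.
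\medskip

These works leave open whether $\Gamma_A(p)$ is residually finite. For the analogous amalgams over $\bQ$, Caprace and Marquis characterized residual nilpotence \cite{CM}, but nilpotent quotients do not account for the simple quotients just mentioned. The non residually finite lattices in two-dimensional complexes found by Wise \cite{Wise}, Burger and Mozes \cite{BM} and Titz Mite and Witzel \cite{TW} are not hyperbolic. Our main result is the following.

\begin{thm}[Theorem \ref{main}]\label{thm_1}
Let $p\geq 31$ be a prime and let $A$ be a non exceptional type. Then $\Gamma_A(p)$ contains an infinite subgroup whose images in the finite quotients of $\Gamma_A(p)$ have bounded order. In particular, $\Gamma_A(p)$ is not residually finite.
\end{thm}

For example, the hyperbolic group
\begin{equation}\label{example}
\left\langle a,b,c \ \middle|\
\begin{aligned}
&a^p,\ b^p,\ c^p,\ [a,b,a],\ [a,b,b],\\
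&[c,a,c],\ [c,a,a,c],\ [c,a,a,a],\\
&[c,b,c],\ [c,b,b,c],\ [c,b,b,b]
\end{aligned}
\right\rangle
\end{equation}
from \cite{CCKW} is not residually finite for $p\geq 31$. This answers Gromov's question in the negative. We claim no priority for the bare existence of a counterexample: our subject is the groups $\Gamma_A(p)$. The method does not reach the exceptional type or the smallest primes, see Remark \ref{thresholds}.
\medskip

Theorem \ref{thm_1} comes from a geometric realization of \textit{all} the finite quotients of $\Gamma_A(p)$. Its simplest form is the following.

\begin{thm}[Theorem \ref{realization}]\label{thm_2}
Let $p\geq 11$ be a prime and let $A$ be any type. Every finite quotient of $\Gamma_A(p)$ is the Galois group of a geometrically connected finite \'etale covering of $\bA^3_{\Fp}$ in which the origin splits completely.
\end{thm}

Here is an outline. Any two of the $x_i$ generate the group of $\Fp$-points of a unipotent algebraic group, so Lang's isogeny \cite{Lang} provides a torsor on each coordinate plane of $\bA^3$. A finite quotient of $\Gamma_A(p)$ glues these three torsors. We choose a toric compactification of $\bA^3$ along whose boundary divisors their wild ramification is no worse than that of an Artin--Schreier covering, and on which the coordinate planes support an ample divisor. Grothendieck's Lefschetz theorem then extends the glued torsor. Its restriction to a boundary divisor yields a projective surface, on which a coset graph appears as a configuration of curves. By the Hodge index theorem, this graph is a better expander than the Alon--Boppana bound allows for large graphs.

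The Lang torsors that we use are modelled on Deligne--Lusztig varieties, and the boundary rays on their compactifications \cite{DL}. The idea of reading the finite quotients of an amalgam on coverings in characteristic $p$ is due to Ihara \cite{Ihara} in the case of modular curves. For the use of positivity of curves on a surface to bound fundamental groups, see Nori \cite{Nori}.

\begin{notation}
The following conventions hold throughout.
\begin{itemize}\itemsep=0.15cm
\item We fix an odd prime $p$ and a type $A$, and put $\Gamma:=\Gamma_A(p)$.
\item When $i,j,k$ appear together, $\{i,j,k\}=\{1,2,3\}$.
\item Schemes are over $\Fp$ unless stated otherwise, and $F$ is the Frobenius. For a smooth connected algebraic group $\gU$, the Lang map $g\mapsto g^{-1}F(g)$ is a finite \'etale torsor under $\gU(\Fp)$ acting on the left \cite{Lang}.
\item If $V,V'$ are subgroups of a group $H$ with $V\cap V'=1$, the \textit{coset graph} of $(H;V,V')$ has vertex set $H/V\sqcup H/V'$, and one edge $\{hV,hV'\}$ for each $h\in H$.
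\end{itemize}
\end{notation}

\section{Triangles of unipotent groups}

\begin{construction}
For $a\in\{1,2\}$, let $\gH_a$ be the algebraic group of pairs $(f,s)$, where $f$ is a polynomial of degree $\leq a$ in a variable $T$ and $s\in\Ga$, with product
$$
(f,s)(f',s')=(f(T)+f'(T+s),\,s+s').
$$
Put $\xi(s):=(0,s)$ and $\eta(t):=(tT^a,0)$. The coordinate $s$ and the coefficient of $T^a$ in $f$ are homomorphisms $\gH_a\to\Ga$. We call them the characters dual to $\xi$ and $\eta$ respectively.

If $a_{ij}=2$, we put $\gU_{ij}=\gU_{ji}:=\gH_2$, $x_i(\cdot):=\xi$ and $x_j(\cdot):=\eta$. If $a_{ij}=a_{ji}=1$ and $i<j$, we do the same with $\gH_1$. In both cases, let $v_i,v_j:\gU_{ij}\to\Ga$ be the characters dual to $x_i(\cdot)$ and $x_j(\cdot)$. Put $U_{ij}:=\gU_{ij}(\Fp)$ and $U_i:=x_i(\Fp)$.
\end{construction}

\begin{lem}\label{vertex_groups}
The following hold.
\begin{enumerate}
\item Via $x_i\mapsto x_i(1)$, the group $\Gamma$ is the amalgam of $U_{12},U_{13},U_{23}$ along $U_1,U_2,U_3$.
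\item The coset graph of $(U_{ij};U_i,U_j)$ has girth at least $2a_{ij}a_{ji}+4$.
\end{enumerate}
\end{lem}

\begin{proof}
Say $\gU_{ij}=\gH_a$ and $x_i(\cdot)=\xi$, so that $a=a_{ij}a_{ji}$. Consider the group presented by $x_i,x_j$ and the relations involving only these two generators. In it, $x_j$, $[x_j,x_i]$ and $[x_j,x_i,x_i]$ generate an abelian normal subgroup of exponent $p$, and the last element is trivial if $a=1$. So this group has order at most $p^{a+2}$. The elements $\xi(1),\eta(1)$ satisfy the relations, and they generate $\gH_a(\Fp)$ because $p$ is odd. Since $\gH_a(\Fp)$ has order $p^{a+2}$, (1) follows.

A cycle of length $2n$ gives a relation $\eta(t_1)\xi(s_1)\cdots\eta(t_n)\xi(s_n)=1$ with non zero parameters. Put $r_m:=s_1+\dots+s_{m-1}$. Then $s_1+\dots+s_n=0$ and $\sum_{m=1}^n t_m(T+r_m)^a=0$. If $n\leq a+1\leq 3$, the $r_m$ are pairwise distinct, so the $(T+r_m)^a$ are linearly independent. Hence $n\geq a+2$.
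\end{proof}

The next computation governs all the ramification in this paper.

\begin{lem}\label{conjugation}
For $i\neq j$, there is a morphism $\Phi_{ij}:\bA^{a_{ij}+1}\to\gU_{ij}$ such that
$$
x_i(s)\,x_j(t)\,x_i(-s)=\Phi_{ij}(t,st,\dots,s^{a_{ij}}t)
$$
and such that $y_{ij}(\tau):=\Phi_{ij}(0,\dots,0,\tau)$ is an injective homomorphism from $\Ga$ to $\ker v_i\cap\ker v_j$. In particular, $\Phi_{ij}(0)=1$.
\end{lem}

\begin{proof}
Say $\gU_{ij}=\gH_a$. If $x_i(\cdot)=\xi$, then $a_{ij}=a$ and the left hand side is $(t(T+s)^a,0)$. This is linear in $t,st,\dots,s^at$, and $y_{ij}(\tau)=(\tau,0)$.

If $x_i(\cdot)=\eta$, then $a_{ij}=1$ and the left hand side is $(sT^a-s(T+t)^a,t)$. We take $\Phi_{ij}(t,\tau)=(-\tau,t)$ if $a=1$, and $\Phi_{ij}(t,\tau)=(-2\tau T-\tau t,t)$ if $a=2$.
\end{proof}

\begin{recollection}\label{developable}
We use the theorem of Gersten and Stallings \cite{Stallings}, in the form of \cite[Theorem II.12.28]{BH}. Consider a triangle of groups with trivial face group, carried by a Euclidean (resp.\ hyperbolic) triangle. Assume that at each vertex, the angle times the girth of the coset graph is at least $2\pi$. Then the vertex groups embed in the amalgam. The amalgam acts on a CAT(0) (resp.\ CAT($-1$)) complex with the triangle as a strict fundamental domain. The stabilizers of the faces of this triangle are the given groups, and the links of its vertices are the coset graphs.
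\end{recollection}

\begin{prop}\label{infinite}
If $A$ has at least one arrow, $\Gamma$ is hyperbolic. For every $A$, the subgroup
$$
\Lambda:=\langle y_{31}(1),\,y_{32}(1)\rangle\subset\Gamma
$$
is infinite.
\end{prop}

\begin{proof}
If $A$ has an arrow, there is a hyperbolic triangle with angles $\pi/(a_{ij}a_{ji}+2)$. By Lemma \ref{vertex_groups} and Recollection \ref{developable}, the group $\Gamma$ then acts properly and cocompactly on a CAT($-1$) complex. This gives the first claim.

For the second claim, apply Recollection \ref{developable} to an equilateral Euclidean triangle. Let $e$ be its edge with stabilizer $U_3$. The ends $o_1,o_2$ of $e$ have stabilizers $U_{13},U_{23}$. Put $g_i:=y_{3i}(1)$. An element of $U_3U_iU_3$ killed by $v_3$ and $v_i$ is trivial, so $g_i\notin U_3U_iU_3$. Since the link of $o_i$ is bipartite, $e$ and $g_ie$ are at least four edges apart in it. Their angular distance is thus at least $4\pi/3\geq\pi$. Hence the edges
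$$
e,\quad g_1e,\quad g_1g_2e,\quad g_1g_2g_1e,\quad\dots
$$
form a local geodesic. In a CAT(0) space a local geodesic is a geodesic, so these edges are pairwise distinct.
\end{proof}

\section{A toric compactification of the affine space}

\begin{notation}\label{constants}
Put $\varepsilon_{ij}:=p$ if $i<j$ and $\varepsilon_{ij}:=1$ if $i>j$. Let $C$ be the $3\times3$ matrix with zero diagonal and entries $c_{ij}:=\varepsilon_{ij}a_{ij}/p$. Let $e_1,e_2,e_3$ be the standard basis of $\bZ^3$ and put
$$
w_i:=-e_i+c_{ij}e_j+c_{ik}e_k\in\bQ^3.
$$
Finally, put
$$
\gamma_1:=\frac{c_{12}+c_{13}c_{32}}{1-c_{13}c_{31}}=\frac{pa_{12}+a_{13}a_{32}}{p-a_{13}a_{31}},
\qquad
\gamma_2:=\frac{c_{21}+c_{23}c_{31}}{1-c_{23}c_{32}}=\frac{a_{21}+a_{23}a_{31}}{p-a_{23}a_{32}}.
$$
These positive numbers depend on the numbering of the generators.
\end{notation}

\begin{lem}\label{numbering}
The generators can be numbered so that the following hold.
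\begin{enumerate}
\item If $p\geq 11$, then $\gamma_1\gamma_2<1$.
\item If $p\geq31$ and $A$ is not exceptional, then $\gamma_1\gamma_2<4(p-1)/p^2$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that some side carries no arrow, and call it $\{1,2\}$. The product of $a_{23}a_{31}$ and $a_{13}a_{32}$ is at most $4$, so after possibly exchanging $1$ and $2$ we have $a_{23}a_{31}\leq2$. If $A$ is an oriented cycle, we arrange that $a_{12}=a_{23}=a_{31}=1$. In both cases, $a_{12}=1$ and $a_{21}+a_{23}a_{31}\leq3$. Thus
$$
\gamma_1\gamma_2\leq \frac{3(p+4)}{(p-2)^2}.
$$
The right hand side is smaller than $1$ for $p\geq11$. It is smaller than $4(p-1)/p^2$ when $p^3-32p^2+32p-16>0$, which holds for $p\geq31$.

If $A$ is exceptional, we arrange that $a_{21}=a_{13}=a_{23}=2$. Then $\gamma_1\gamma_2=4(p+2)/(p-2)^2$, which is smaller than $1$ for $p\geq11$.
\end{proof}

\textit{From now on, we assume that $\gamma_1\gamma_2<1$.} For toric varieties we refer to \cite{Fulton}.

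\begin{lem}\label{fan}
The eight cones spanned by $r_1,r_2,r_3$ with $r_i\in\{e_i,w_i\}$ are the maximal cones of a complete simplicial fan. Let $X$ be its toric variety, and let $D_i,E_i\subset X$ be the divisors attached to the rays through $e_i,w_i$. Then $D:=D_1\cup D_2\cup D_3$ is the support of an ample effective Cartier divisor.
\end{lem}

\begin{proof}
Inequalities between vectors are meant coordinatewise. Choose positive rational numbers $d_1,d_2$ with $d_1>\gamma_1d_2$ and $d_2>\gamma_2d_1$. If $d_3\in\bQ$ is slightly larger than $c_{31}d_1+c_{32}d_2$, then $Cd<d$. Hence every principal submatrix $C_I$ has spectral radius less than $1$, and $(1-C_I)^{-1}=\sum_nC_I^n$ has non negative entries. Consider
$$
\Delta:=\{b\in\bR^3 \ :\ Cb\leq b\leq d\}.
$$
Every $b\in\Delta$ satisfies $b\geq0$, and $d/2$ is an interior point. So $\Delta$ is a three-dimensional rational polytope. For $b\in\Delta$ we have $(Cb)_i\leq(Cd)_i<d_i$, so the equalities $b_i=d_i$ and $b_i=(Cb)_i$ exclude each other. A vertex thus satisfies exactly one of them for each $i$.

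Conversely, let $I\subset\{1,2,3\}$. There is a unique $b$ with $b_i=(Cb)_i$ for $i\in I$ and $b_i=d_i$ for $i\notin I$. It satisfies $(d-b)_I=(1-C_I)^{-1}(d-Cd)_I\geq0$. So $b\leq d$, and then $b\in\Delta$.

Now $-\Delta$ is defined by $\langle m,e_i\rangle\geq-d_i$ and $\langle m,w_i\rangle\geq0$. Its normal fan is therefore the one in the statement, and the associated ample $\bQ$-divisor is $\sum d_iD_i$.
\end{proof}

Let $t_1,t_2,t_3$ be the coordinates of the torus. The complement of $E_1\cup E_2\cup E_3$ in $X$ is $\bA^3=\Spec\Fp[t_1,t_2,t_3]$. We have $D_k\cap E_k=\emptyset$, and $D_1\cap D_2\cap D_3$ is the origin of $\bA^3$. We put $X_k:=X-E_k$.

\section{Ramification of Lang torsors}

\begin{construction}\label{Y}
Let $\gQ\subset\gU_{12}\times\gU_{13}\times\gU_{23}$ be the subgroup of triples $(g_{ij})$ such that $v_i(g_{ij})=v_i(g_{ik})$ for every $i$, where $g_{ji}:=g_{ij}$. We denote this common value by $v_i$. As a scheme, $\gQ$ is an affine space. Let $P\subset\bA^3\times\gQ$ be defined by
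\begin{equation}\label{lang}
g_{ij}^{-1}F(g_{ij})=x_i(t_i)\,x_j(t_j)\qquad\text{for } i<j.
\end{equation}
Then $P\to\bA^3$ is a torsor under $Q:=\gQ(\Fp)$, and $v_i^p-v_i=t_i$ on $P$.

Let $\pi:Y\to X$ be the normalization of $X$ in $P$. Put $Y_k:=\pi^{-1}(X_k)$. Let $Z$ and $Z_k\subset Y_k$ be the reduced inverse images of $D$ and $D_k$.
\end{construction}

For an ordered pair $i\neq k$, we define $h_{ik}:P\to\gU_{ik}$ by
$$
h_{ik}:=g_{ik}\,x_i(-v_i).
$$
Then $h_{ik}^{-1}F(h_{ik})=x_i(v_i)\,g_{ik}^{-1}F(g_{ik})\,x_i(-v_i^p)$. By \eqref{lang}, this is the conjugate of $x_k(t_k)$ by $x_i(v_i^p)$ if $i<k$, and by $x_i(v_i)$ if $i>k$. Lemma \ref{conjugation} thus gives
\begin{equation}\label{lang_h}
h_{ik}^{-1}F(h_{ik})=\Phi_{ik}\big(t_k,\ v_i^{\varepsilon_{ik}}t_k,\ \dots,\ v_i^{\varepsilon_{ik}a_{ik}}t_k\big).
\end{equation}
The rays $w_i$ were chosen so that the right hand side is regular on $Y_k$.

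Let $P_{ij}$ be the $U_{ij}$-torsor on the $(t_i,t_j)$-plane defined by \eqref{lang}. Let $Y_k'$ be the normalization of $X_k$ in the covering $P_{ij}\times\bA^1\to\bA^3$.

\begin{lem}\label{unramified}
The morphism $Y_k\to Y_k'$ is finite \'etale. For $i\neq k$, the map $h_{ik}$ extends to a morphism $Y_k\to\gU_{ik}$. Its restriction to $Z_k$ is a locally constant function with values in $U_{ik}$.
\end{lem}

\begin{proof}
Let $0\leq r\leq a_{ik}$. We show that $v_i^{\varepsilon_{ik}r}t_k$ is regular on the normal scheme $Y'_k$. It is regular over $\bA^3$, so we only have to consider the divisors above $E_i$ and $E_j$. Along $E_j$, both $t_i$ and $t_k$ have positive valuation, and $v_i$ is integral over $\Fp[t_i]$. Along a divisor above $E_i$, normalize the valuation $\nu$ by $\nu(t_i)=-1$. Then $\nu(t_k)=c_{ik}$ and $\nu(v_i)=-1/p$. Hence
$$
\nu(v_i^{\varepsilon_{ik}r}t_k)=c_{ik}-\varepsilon_{ik}r/p\geq0.
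$$
Every component of the inverse image of $D_k$ in $Y_k'$ dominates $D_k$. So $v_i^{\varepsilon_{ik}r}t_k$ vanishes on this inverse image.

The right hand side of \eqref{lang_h} is thus a morphism $Y_k'\to\gU_{ik}$, equal to $1$ above $D_k$. Pulling back the Lang map, we get a finite \'etale covering of $Y_k'$. Let $Y_k''$ be the fibre product of this covering with the analogous one for $(j,k)$. It is normal, and $(h_{ik},h_{jk})$ identifies $P$ with an open and closed subscheme of $Y''_k\times_X\bA^3$. Hence $Y_k$ is open and closed in $Y_k''$. All the claims follow.
\end{proof}

\begin{lem}\label{CM}
The scheme $Y_k$ is Cohen--Macaulay.
\end{lem}

\begin{proof}
By Lemma \ref{unramified}, it is enough to treat $Y_k'$. Let $\Spec R\subset X_k$ be the chart of a cone spanned by $e_k,r_i,r_j$, and let $\Spec B$ be its inverse image in $Y'_k$. Let $K$ be the total ring of fractions of $P_{ij}$. Then $R$ is a graded subring of $K[t_k]$ for the degree in $t_k$. Since $B$ is the integral closure of $R$ in $K[t_k]$, it is graded as well.

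Let $\theta\in R$ be a non constant monomial whose exponent is orthogonal to $r_i$ and $r_j$, and let $n_0>0$ be its degree. The ring $R_0$ is a normal domain of dimension $2$. The rings $R$ and $B$ are finite over the polynomial ring $R_0[\theta]$.

The function $\theta$ is invertible outside $D_k$. If $u\in B_n$ with $n\geq n_0$, then $u/\theta$ lies in $K[t_k]$, so it has no pole above $D_k$ either. Thus $u/\theta\in B$ by normality. Therefore
$$
B\simeq N\otimes_{R_0}R_0[\theta]\qquad\text{with } N:=B_0\oplus\dots\oplus B_{n_0-1}.
$$
Let $\mathfrak m$ be a maximal ideal of $R_0$. Since $B$ is normal, it has depth $2$ at the height two prime $\mathfrak mR_0[\theta]$. Hence $N$ has depth $2$ at $\mathfrak m$. So $N$ is a maximal Cohen--Macaulay module over $R_0$, and $B$ is one over $R_0[\theta]$.
\end{proof}

\section{Finite quotients and coverings}

In this section and the next, $\varphi:\Gamma\to G$ is a homomorphism to a finite group. Torsors are left torsors.

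\begin{construction}\label{gluing}
By Lemma \ref{unramified}, the formula
$$
\sigma_{kj}:=\varphi(h_{ij})\,\varphi(h_{ik})^{-1}
$$
defines a locally constant function $Z_j\cap Z_k\to G$. We have $\sigma_{jk}=\sigma_{kj}^{-1}$. The triple intersection $Z_1\cap Z_2\cap Z_3$ lies above the origin, where $g_{ij}\in U_{ij}$ and $v_i\in\Fp$. The two copies of $x_i(-v_i)$, in $U_{ij}$ and in $U_{ik}$, are equal in $\Gamma$. So on the triple intersection,
$$
\sigma_{kj}=\varphi(g_{ij})\,\varphi(g_{ik})^{-1}.
$$
The cocycle condition follows. Finite surjective morphisms are of effective descent for finite \'etale coverings \cite[IX 4.7]{SGA1}. We thus obtain a $G$-torsor $\cT_Z$ on $Z$, with sections $s_k$ over $Z_k$ such that $s_k=\sigma_{kj}\,s_j$ on $Z_j\cap Z_k$.
\end{construction}

\begin{recollection}\label{Leff}
Let $H\subset\bP^3$ be a plane. By Grothendieck's effective Lefschetz theorem \cite[X 2.2]{SGA2}, completion along $H$ is an equivalence from the category of germs of vector bundles on Zariski neighbourhoods of $H$ to the category of vector bundles on the formal completion of $\bP^3$ along $H$.
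\end{recollection}

\begin{prop}\label{extension}
Restriction to $Z$ is an equivalence from the category of germs of $G$-torsors on Zariski neighbourhoods of $Z$ in $Y$ to the category of $G$-torsors on $Z$. The complement of such a neighbourhood is finite.
\end{prop}

\begin{proof}
By Lemma \ref{fan}, the set $Z$ is the zero locus of a section of an ample line bundle on $Y$. This gives the last claim. Extend this section to a homogeneous system of parameters of the section ring, and take powers of equal degree. We get a finite morphism $f:Y\to\bP^3$ and a plane $H$ such that $f^{-1}(H)=Z$ as sets. The open sets $f^{-1}(V)$ with $V\supset H$ are cofinal among the neighbourhoods of $Z$. The scheme $Y$ has pure dimension $3$, and it is Cohen--Macaulay along $Z$ by Lemma \ref{CM}. So $f_*\cO_Y$ is locally free near $H$.

A $G$-torsor on $Z$ lifts uniquely to each infinitesimal neighbourhood of $Z$ in $Y$. Push the structure sheaves of these lifts forward along $f$. The result is a vector bundle on the formal completion of $\bP^3$ along $H$. It is an algebra over the completion of $f_*\cO_Y$, and $G$ acts on it. These structures are given by morphisms of vector bundles. By Recollection \ref{Leff}, they come from a finite $f_*\cO_Y$-algebra $\cA$ with an action of $G$, defined on a neighbourhood $V$ of $H$.

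The finite morphism $\Spec\cA\to f^{-1}(V)$ is a $G$-torsor over every infinitesimal neighbourhood of $Z$. By the local criterion for flatness, it is flat above $Z$. It is therefore a $G$-torsor over a Zariski neighbourhood of $Z$. This proves essential surjectivity. Full faithfulness follows in the same way from Recollection \ref{Leff}.
\end{proof}

We denote by $\cT$ an extension of $\cT_Z$ to a neighbourhood of $Z$. By Lemma \ref{numbering}, the next statement implies Theorem \ref{thm_2}.

\begin{thm}\label{realization}
Assume that $\gamma_1\gamma_2<1$ and that $\varphi$ is surjective. Then there is a geometrically connected $G$-torsor on $\bA^3_{\Fp}$ whose fibre at the origin is trivial.
\end{thm}

\begin{proof}
For $q=(q_{ij})\in Q$ and a point $\zeta$ of $Y_j$, we have $h_{ij}(q\zeta)=q_{ij}\,h_{ij}(\zeta)\,x_i(-v_i(q))$. Hence $\sigma_{kj}(q\zeta)=\varphi(q_{ij})\,\sigma_{kj}(\zeta)\,\varphi(q_{ik})^{-1}$ on $Z_j\cap Z_k$. So the formula
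$$
q\cdot\big(g\,s_k(\zeta)\big):=g\,\varphi(q_{ij})^{-1}s_k(q\zeta),\qquad g\in G,
$$
defines an action of $Q$ on $\cT_Z$ which commutes with $G$. By Proposition \ref{extension}, this action extends to $\cT$ outside a finite $Q$-stable subset of $Y$. Thus $\cT$ descends along $P\to\bA^3$ to a $G$-torsor on the complement of a finite set. By Zariski--Nagata purity \cite[X 3.3]{SGA1}, the latter extends to a $G$-torsor $\cT_0$ on $\bA^3$.

Let $\zeta_0\in P(\Fp)$ be the point $t=0$, $g=1$. The point $s_k(\zeta_0)$ does not depend on $k$. Its image $b\in\cT_0$ is a rational point above the origin. Consider the affine line in $Z_k$ parametrized by
$$
t_i=v^p-v,\quad t_j=t_k=0,\quad g_{ij}=x_i(v),\quad g_{ik}=x_i(v),\quad g_{jk}=1.
$$
It passes through $\zeta_0$ for $v=0$. For $v=1$ it passes through $q\zeta_0$, for some $q$ with $q_{ij}=x_i(1)$. Composing with $s_k$, we get a map $\bA^1\to\cT_0$ joining $b$ to $\varphi(x_i)b$. Hence the geometric component of $b$ is stable under every $\varphi(x_i)$, and so under $G$.
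\end{proof}

\section{Bounding finite quotients with the Hodge index theorem}

We now work over $\Fpbar$ and restrict $\cT$ to a surface lying above $E_3$. Let $\Sigma$ be the complete toric surface, with torus coordinates $\tau_1,\tau_2$, whose rays are spanned by
$$
(1,0),\quad(0,1),\quad(-1,\gamma_1),\quad(\gamma_2,-1).
$$
By Notation \ref{constants}, the vectors $w_1+c_{13}w_3$ and $w_2+c_{23}w_3$ are positive multiples of $(-1,\gamma_1,0)$ and $(\gamma_2,-1,0)$. So the isomorphism $\bR e_1\oplus\bR e_2\to\bR^3/\bR w_3$ carries the fan of $\Sigma$ to the fan of $E_3$. It induces a finite toric morphism $\Sigma\to E_3$.

For $i=1,2$, the inverse image of $D_i$ in $\Sigma$ is the closure $\Sigma_i$ of the line $\tau_i=0$ of $\bA^2\subset\Sigma$. The curves $\Sigma_1,\Sigma_2$ are $\bQ$-Cartier, and they meet only at the origin.

\begin{lem}\label{self}
We have $\Sigma_1^2=-\gamma_2$ and $\Sigma_2^2=-\gamma_1$.
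\end{lem}

\begin{proof}
There are positive rational multiples $W_1,W_2$ of the curves attached to the last two rays such that
$$
\dv\tau_1=\Sigma_1-W_1+\gamma_2W_2,\qquad \dv\tau_2=\Sigma_2+\gamma_1W_1-W_2.
$$
We have $\Sigma_1\cdot W_1=0$ and $\Sigma_1\cdot\Sigma_2=1$. The second relation gives $\Sigma_1\cdot W_2=1$, and then the first gives $\Sigma_1^2=-\gamma_2$. The other case is symmetric.
\end{proof}

Let $S$ be the normalization of $\Sigma$ in the \'etale covering of $\bA^2$ given by
$$
u_1^p-u_1=\tau_1,\qquad u_2^p-u_2=\tau_2.
$$
For $\alpha,\beta\in\Fp$, let $L_\alpha,M_\beta\subset S$ be the closures of the lines $u_1=\alpha$ and $u_2=\beta$. The inverse image of $\Sigma_1$ is the union of the $L_\alpha$, and each of them has degree $p$ over $\Sigma_1$. The function $\tau_1$ is regular near $\Sigma_1$, so $u_1$ is regular near every $L_\alpha$. Hence the $L_\alpha$ are pairwise disjoint. The same statements hold for $\Sigma_2$ and the $M_\beta$. Finally, $L_\alpha$ and $M_\beta$ meet only at the smooth point $(\alpha,\beta)$, and they do so transversely.

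\begin{lem}\label{surface}
The morphism $S\to\Sigma\to E_3\subset X$ lifts to a morphism $\iota:S\to Y$ such that, on the $(u_1,u_2)$-plane,
$$
h_{31}\circ\iota=y_{31}(u_1),\qquad h_{32}\circ\iota=y_{32}(u_2).
$$
\end{lem}

\begin{proof}
Put $W:=\Spec\Fpbar[z,(1-z^{p-1})^{-1},\tau_1,\tau_2]$, and
$$
t_1:=z^{a_{31}}\tau_1,\qquad t_2:=z^{a_{32}}\tau_2,\qquad t_3:=z^{-p}-z^{-1}.
$$
For $m\in\bZ^3$ we have
$$
t^m=\tau_1^{m_1}\,\tau_2^{m_2}\,z^{p\langle m,w_3\rangle}\,(1-z^{p-1})^{m_3}.
$$
So these formulas define a morphism from $W$ to the chart of the cone spanned by $e_1,e_2,w_3$. On the plane $z=0$, it is the restriction of $\Sigma\to E_3$ to $\bA^2$.

Consider the finite \'etale covering of $W$ obtained by adjoining $g_{12}$ subject to \eqref{lang}, and $h_{31},h_{32}$ subject to
$$
h_{3i}^{-1}F(h_{3i})=\Phi_{3i}(z^{a_{3i}}\tau_i,\dots,z\tau_i,\tau_i).
$$
On it, the functions $v_3(h_{3i})$ and $v_i(h_{3i})-v_i(g_{12})$ take values in $\Fp$. Let $W'$ be the open and closed subscheme where they vanish. For $z\neq0$, the equation above is \eqref{lang_h} with $v_3=1/z$. So setting $g_{3i}:=h_{3i}\,x_3(1/z)$ gives an $X$-morphism from the locus $z\neq0$ of $W'$ to $P$. Since $W'$ is normal and $\pi$ is finite, it extends to $W'\to Y_1\cap Y_2$. By density, the maps $h_{3i}$ of Lemma \ref{unramified} pull back to the $h_{3i}$ on $W'$.

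By Lemma \ref{conjugation}, the formulas
$$
z=0,\quad\tau_i=u_i^p-u_i,\quad g_{12}=1,\quad h_{3i}=y_{3i}(u_i)
$$
define a morphism from the $(u_1,u_2)$-plane to $W'$, hence to $Y$. It extends to $S$, because $S$ is normal and $\pi$ is finite.
\end{proof}

In $\widetilde G:=\Fp\times\Fp\times G$, consider the two subgroups of order $p$
$$
V_1:=\{(\alpha,0,\varphi(y_{31}(\alpha)))\}_{\alpha\in\Fp},\qquad
V_2:=\{(0,\beta,\varphi(y_{32}(\beta)))\}_{\beta\in\Fp}.
$$
Let $H_\varphi$ be the subgroup that they generate. It surjects onto $\varphi(\Lambda)$. The coset graph of $(H_\varphi;V_1,V_2)$ is connected and $p$-regular.

\begin{prop}\label{spectral}
The second largest eigenvalue of the adjacency matrix of the coset graph of $(H_\varphi;V_1,V_2)$ is at most $p\sqrt{\gamma_1\gamma_2}$.
\end{prop}

\begin{proof}
The morphism $\iota$ sends $L_\alpha$ into $Z_1$ and $M_\beta$ into $Z_2$. So $\iota^*\cT$ is a $G$-torsor on an open subset of $S$ containing all these curves. Let $S'$ be the normalization of $S$ in this torsor. It is a finite disjoint union of normal projective surfaces.

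The inverse image of $L_\alpha$ in $S'$ is the disjoint union of the curves $g\,s_1(L_\alpha)$ for $g\in G$. We say that these curves are of the first kind. The curves $g\,s_2(M_\beta)$ are of the second kind. Two distinct curves of the same kind are disjoint. By Construction \ref{gluing} and Lemma \ref{surface}, at the point $(\alpha,\beta)$ we have
$$
s_1=\varphi(y_{32}(\beta))\,\varphi(y_{31}(\alpha))^{-1}s_2.
$$
Thus $g\,s_1(L_\alpha)$ meets $g's_2(M_\beta)$ if and only if $g\,\varphi(y_{32}(\beta))=g'\varphi(y_{31}(\alpha))$. In that case they meet transversely at a single smooth point. Now attach the coset $(\alpha,0,g)V_2$ to $g\,s_1(L_\alpha)$, and the coset $(0,\beta,g')V_1$ to $g's_2(M_\beta)$. This identifies the dual graph of our configuration with the coset graph of $(\widetilde G;V_1,V_2)$.

The finite morphism $\rho:S'\to\Sigma$ is \'etale above the generic point of $\Sigma_1$. So $\rho^*\Sigma_1$ is the sum of the curves of the first kind. Since these are disjoint, each such curve $L$ is $\bQ$-Cartier. By the projection formula and Lemma \ref{self},
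$$
L^2=L\cdot\rho^*\Sigma_1=p\,\Sigma_1^2=-p\gamma_2.
$$
Likewise, the curves of the second kind have self-intersection $-p\gamma_1$.

The coset graph of $(H_\varphi;V_1,V_2)$ is a connected component of the dual graph. So its curves lie on a single component of $S'$. Let $J$ be its adjacency matrix, and put $\mu:=(\gamma_1/\gamma_2)^{1/4}$. Multiply its curves of the first kind by $\mu$, and those of the second kind by $\mu^{-1}$. The intersection matrix of the resulting $\bR$-divisors is
$$
J-p\sqrt{\gamma_1\gamma_2}\cdot\mathrm{Id}.
$$
By the Hodge index theorem \cite[V 1.9]{Hartshorne}, applied on a resolution of singularities of this component, this matrix has at most one positive eigenvalue counted with multiplicity.
\end{proof}

\begin{recollection}\label{AB}
Let $\lambda<2\sqrt{p-1}$. By the Alon--Boppana theorem \cite{Nilli}, there are only finitely many finite connected $p$-regular graphs whose second largest adjacency eigenvalue is at most $\lambda$.
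\end{recollection}

\begin{thm}\label{main}
Assume that $\gamma_1\gamma_2<4(p-1)/p^2$. By Lemma \ref{numbering}, this holds for a suitable numbering if $p\geq31$ and $A$ is not exceptional. Then there is an integer $N$ such that the image of the infinite subgroup $\Lambda$ in any finite quotient of $\Gamma_A(p)$ has order at most $N$. In particular, $\Gamma_A(p)$ is not residually finite.
\end{thm}

\begin{proof}
The assumption implies $\gamma_1\gamma_2<1$, so the preceding results apply. It also reads $p\sqrt{\gamma_1\gamma_2}<2\sqrt{p-1}$. By Proposition \ref{spectral} and Recollection \ref{AB}, the number $|H_\varphi|$ of edges of the coset graph is bounded by an integer $N$ independent of $G$ and $\varphi$. Hence $|\varphi(\Lambda)|\leq N$.

By Proposition \ref{infinite}, the group $\Lambda$ contains $N+1$ distinct elements. If $\Gamma_A(p)$ were residually finite, they would remain distinct in some finite quotient.
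\end{proof}

\begin{cor}
Let $p\geq31$, and let $A$ be non exceptional with at least one arrow. Then $\Gamma_A(p)$ has a torsion-free hyperbolic subgroup of index at most $p^9$ which is not residually finite.
\end{cor}

\begin{proof}
Killing $x_k$ defines a retraction $\Gamma\to U_{ij}$. The three retractions give a homomorphism $\Gamma\to Q$ which is injective on each $U_{ij}$, and $|Q|\leq p^9$. A finite subgroup of $\Gamma$ fixes a point of the CAT(0) complex, so it is conjugate into some $U_{ij}$. Hence the kernel is torsion-free. Hyperbolicity and the failure of residual finiteness both pass to subgroups of finite index.
\end{proof}

\begin{rem}\label{thresholds}
For particular types, Theorem \ref{main} applies to smaller primes. For the group \eqref{example}, we have $a_{13}=a_{23}=2$ and $\gamma_1\gamma_2=3(p+2)/(p-2)^2$, so $p\geq29$ suffices. For the type with the single arrow $1\to3$, we have $\gamma_1\gamma_2=2(p+2)/((p-1)(p-2))$, so $p\geq11$ suffices. For the exceptional type, $p\gamma_1\gamma_2$ tends to $4$ from above. The bound of Proposition \ref{spectral} then just misses the Alon--Boppana threshold, and we do not know whether $\Gamma_A(p)$ is residually finite.
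\end{rem}

\end{document}
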